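\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\title{Morphisms between quasi-projective varieties and compatible skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hrushovski and Loeser showed that the Berkovich analytification of a quasi-projective variety deformation retracts onto a skeleton. We prove a relative version of their theorem. Every morphism $X\to Y$ of quasi-projective varieties, with $Y$ integral, acquires compatible strong deformation retractions of source and target onto skeleta after base change by a blow-up of $Y$. It also acquires a continuous fibrewise retraction onto a relative skeleton. Over a curve no blow-up is needed. Over a surface the blow-up cannot be omitted, even for a flat surjective family of curves, and this answers a question of Welliaveetil in the negative. There is no restriction on singularities or on the characteristic.
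\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field which is complete for a non-trivial non-Archimedean absolute value. By \cite[Theorem 14.2.1]{HL}, the analytification of a quasi-projective $k$-variety admits a strong deformation retraction onto a skeleton. We ask whether a morphism can be reduced to a map of skeleta in the same way.

We say that $\phi:X\to Y$ \emph{admits compatible retractions} if there are strong deformation retractions $H_X$ of $X^\an$ and $H_Y$ of $Y^\an$ onto skeleta such that
\begin{equation}\label{compat}
\phi^\an(H_X(t,x))=H_Y(t,\phi^\an(x))\qquad (t\in[0,1],\ x\in X^\an).
\end{equation}
Skeleta are defined in Section 2.1. Those we construct are homeomorphic to unions of open simplices of finite simplicial complexes, and to finite simplicial complexes when the variety is projective. We begin with the case where the base is a curve, since there the answer is simplest.

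\begin{thm}\label{curve}
Every morphism $\phi:X\to Y$ of quasi-projective varieties with $\dim Y\le1$ admits compatible retractions.
\end{thm}

Welliaveetil \cite[Statement 1]{W3} raised the question whether compatible deformation retractions onto finite simplicial complexes exist for all flat surjective morphisms. This fails over a surface.

\begin{thm}\label{counter}
There is a flat surjective morphism $\phi:X\to Y=\A^2_k$, with $X$ affine and with fibres of pure dimension one, which has the following property. Let $H_X$ and $H_Y$ be homotopies which start at the identity and satisfy \eqref{compat}, and suppose that $H_Y(1,\cdot)$ is a retraction. Then its image is not homeomorphic to a union of open simplices of a finite simplicial complex.
\end{thm}

In this example the fibres degenerate at the origin in a way that depends on the direction of approach. That suggests blowing up the base. Our main theorem says that this always suffices.

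\begin{thm}\label{main}
Let $\phi:X\to Y$ be a morphism of quasi-projective varieties with $Y$ integral, and let $\xi:X\to\Gamma_0^N$ be a definable map. There is a blow-up $Y'\to Y$ such that $\phi':X'=X\times_YY'\to Y'$ has the following properties.
\begin{enumerate}
\item There is a strong deformation retraction of $X'^{\an}$ which moves every point within its fibre over $Y'^{\an}$ and whose image $\Upsilon$ is a relative skeleton (Definition \ref{relsk}). In particular the part of $\Upsilon$ above any skeleton of $Y'^{\an}$ is a skeleton.
\item The morphism $\phi'$ admits compatible retractions.
\end{enumerate}
In both statements the homotopy of $X'^{\an}$ preserves $\xi$. Both remain true after any base change $Y''\to Y'$ with $Y''$ quasi-projective.
\end{thm}

\begin{rem}
Through $\xi$ one can preserve finitely many subvarieties and semi-algebraic subsets, or a function such as the splitting radius of \cite{W1}. The morphism in Theorem \ref{counter} is not proper. We do not decide whether the blow-up can be avoided in (2) when $\phi$ is proper and no $\xi$ is prescribed.
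\end{rem}

We now compare these statements with earlier work. Finite morphisms are covered by the equivariant theorem of \cite{HL}, and their skeleta are studied in \cite{W1,W2}. Berkovich \cite{B2} constructed functorial retractions in the presence of polystable models. In \cite[\S11.7]{HL} the retractions of the fibres of a morphism are chosen definably in the base point, but not continuously. The closest results are in \cite{W3}, where compatible retractions are obtained over a constructible partition of the base, Zariski locally over a smooth curve, and globally over a smooth curve in relative dimension one. The papers \cite{HL,W3} also treat stable completions, whereas we work only with Berkovich spaces. The pattern of our three theorems is familiar from stratification theory, where maps to a curve behave well, general maps do not \cite{Th}, and blowing up the base repairs them \cite{Sa}.

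The outline of our construction is that of \cite[Chapter 11]{HL}: an inflation, a homotopy along curves, and a lifted homotopy of the base. The use of divisors which are flat over the base appears in \cite{W3}. Two things are different here.

First, the inflation of \cite{HL} moves points within balls over which a finite cover splits. In a family the radius of these balls can tend to zero along a whole fibre. We ask only that paths lift uniquely, and we control this by a homogeneity argument similar in spirit to radialization \cite{Te}.

Second, all our paths increase the norms of polynomials, so those which are loops are constant. With a suitable stopping time, this shows that the homotopy fixes its image, and the tropical homotopy of \cite[\S11.5]{HL} is not needed. When $Y$ is a point we obtain a new proof of the Hrushovski--Loeser theorem over $k$.

Section 2 contains definitions and formal lemmas. Sections 3 and 4 treat finite covers of a family of lines. In Section 5 we prove a fibrewise theorem for $\PP^n\times Y$, from which Theorems \ref{main} and \ref{curve} are derived in Section 6. Section 7 proves Theorem \ref{counter} and can be read independently.

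\medskip
\noindent\emph{Notation.} A variety is a reduced separated $k$-scheme of finite type, and fibre products carry their reduced structure. Value groups are written multiplicatively. The letter $K$ denotes a complete real valued extension of $k$. The letter $L$ denotes a \emph{large} one: algebraically closed, spherically complete and with value group $\R_{>0}$. We write $\eta_{a,r}$ for the maximal point of the closed disc with centre $a$ and radius $r\geq0$.

\section{Preliminaries}

\subsection{Definable sets and skeleta}
Definable means definable in ACVF with parameters in $k$, and $\Gamma_0$ is the value sort together with $0$. Let $Z\subset B\times\Gamma_0^N$ be definable and $z\in B_K^\an$. We write $Z_z\subset\R_{\ge0}^N$ for the fibre of $Z(L)$ at any $L$-point above $z$. In particular definable maps $B\to\Gamma_0^N$ make sense on $B_K^\an$. Quantifier elimination shows that $Z_z$ is well defined, and gives the following two facts.
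\begin{itemize}
\item[(D1)] If $B$ is affine, there are finitely many $f_i\in\cO(B)$ such that $Z_z$ is given by a fixed formula of $\Gamma_0$ in the parameters $|f_i(z)|$. In a product of projective spaces the same holds with normalized absolute values of multihomogeneous forms. We say that the $f_i$ \emph{determine} $Z$.
\item[(D2)] If $B=\A^1\times S$, the set $Z_{\eta_{a,r}}$, taken in the fibre over $s$, depends definably on $(s,a,r)$.
\end{itemize}
The definable subsets of $\R_{\ge0}^N$ are the Boolean combinations of monomial inequalities. We call them \emph{semi-linear}. They are real semi-algebraic.

\begin{defi}
A subset $\Sigma\subset B^\an$ is a \emph{skeleton} if, for every quasi-finite morphism $X\to B$, the preimage $X_\Sigma$ of $\Sigma$ has semi-linear image under every definable map $X\to\Gamma_0^N$, and some such map is injective on $X_\Sigma$.
\end{defi}

This is modelled on the $\Gamma$-internal sets of \cite{HL}. The point $(\operatorname{Spec}k)^\an$ is a skeleton, and so is the intersection of a skeleton with a definable set. By (D1), a compact skeleton in a projective variety is homeomorphic to a compact semi-linear set, hence to a finite simplicial complex. Its intersection with a definable set is a union of open simplices of a suitable triangulation.

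\subsection{Forms}
For a form $f\in K[x_0,\dots,x_n]$ and $z\in\PP_K^{n,\an}$ put
\[
\|f\|(z)=|f(z)|/\max_i|x_i(z)|^{\deg f}.
\]
Write $\partial^\alpha$ and $\partial_i^m$ for Hasse derivatives. For $\sigma\in[0,1]$ define points $J^i_\sigma z$ and $J_\sigma z$ by
\begin{equation}\label{J}
\|f\|(J^i_\sigma z)=\max_m\|\partial_i^mf\|(z)\,\sigma^m,\qquad
\|f\|(J_\sigma z)=\max_\alpha\|\partial^\alpha f\|(z)\,\sigma^{|\alpha|}.
\end{equation}
Thus $J^i_\sigma$ replaces $x_i$ by the generic point of the disc of radius $\sigma\max_l|x_l|$ around it, and $J_\sigma=J^n_\sigma\circ\dots\circ J^0_\sigma$. Applied fibrewise, these are self-maps of $(\PP^n\times Y)^\an$ which are jointly continuous in $(\sigma,z)$.

A \emph{primitive form} $Q$ of degree $e$ on $\PP^n\times Y$ is a morphism from $Y$ to the projective space of forms of degree $e$. Over $y\in Y^\an$ we represent it by a form $Q_y$ whose largest coefficient has absolute value $1$. The functions $\|\partial^\alpha Q\|$ are then continuous, definable and at most $1$. At each point one of them, with $|\alpha|=e$, equals $1$.

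\begin{lem}\label{prim}
Let $Y$ be integral and projective, and let $f_1,\dots,f_m$ be bihomogeneous forms on $\PP^n\times Y$. There are a blow-up $Y'\to Y$ and a primitive form $Q$ on $\PP^n\times Y'$ such that, over each $y\in Y'$, every $f_j$ either vanishes identically or divides $Q_y$.
\end{lem}
\begin{proof}
Each non-zero $f_j$ gives a rational map from $Y$ to a projective space of forms. Let $Y'$ be the closure of the joint graph, and let $Q$ be the product of the resulting primitive forms. A projective birational morphism to $Y$ is a blow-up.
\end{proof}

\subsection{A continuity criterion}
\begin{lem}\label{light}
Let $p:A\to W$ be a continuous map of compact Hausdorff spaces. For each $a\in A$ let $h(\cdot,a)$ be a path in $A$ starting at $a$. Suppose that $p\circ h$ is continuous on $[0,1]\times A$.
\begin{enumerate}
\item If $p$ has finite fibres and each $h(\cdot,a)$ is the only path from $a$ with its projection, then $h$ is continuous.
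\item If $p(h(t,a))=p(a)$ for all $t$ and $a$, then $h$ is continuous at $(t,a)$ whenever the fibre of $p$ through $a$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $p^{-1}(w)$ is finite, and choose small disjoint neighbourhoods of its points. Since $p$ is closed, they cover $p^{-1}(V)$ for some neighbourhood $V$ of $w$. So every connected subset of $p^{-1}(V)$ lies in one of them. This proves (2).

In (1) it shows that the paths $h(\cdot,a)$ are equicontinuous, because their projections are. By Ascoli's theorem they form a relatively compact family. As $a\to a_0$, any cluster point is a path from $a_0$ with the same projection as $h(\cdot,a_0)$, and so equals $h(\cdot,a_0)$.
\end{proof}

\subsection{Adapted paths and relative skeleta}
A \emph{chart} on a variety $B$ is a finite morphism $X\to B_0$, where $B_0\subset B$ is a locally closed affine subvariety. A \emph{datum} $\cD$ on $B$ consists of finitely many charts and finitely many definable sets $Z\subset B\times\Gamma_0^N$. To add a definable map to a datum means to add its graph.

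\begin{defi}
A path $\gamma$ in $B_K^\an$ is \emph{$\cD$-adapted} if the following hold.
\begin{itemize}
\item[(A1)] Each $Z_{\gamma(t)}$ is independent of $t$, and $\gamma$ lies either inside or outside each $B_0$.
\item[(A2)] Suppose that $\gamma$ lies inside $B_0$. For every subinterval $[t_0,t_1]$, each point of $X_K^\an$ above $\gamma(t_0)$ is the origin of exactly one lift of $\gamma|_{[t_0,t_1]}$. Along this lift $|f|$ is non-decreasing for all $f\in\cO(X)\otimes_kK$.
\end{itemize}
\end{defi}

Adapted paths are stable under restriction, concatenation and non-decreasing reparametrization.

Let $Y''\to Y$ be a morphism, let $y\in Y''^{\an}$ and put $K=\mathcal H(y)$. The fibre of $(\PP^n\times Y'')^\an$ over $y$ is $\PP_K^{n,\an}$, which is also a subspace of $(\PP^n\times Y)_K^\an$. A path in such a fibre is called \emph{vertical}. It therefore makes sense to ask that it be adapted to a datum on $\PP^n\times Y$. Such a datum can be pulled back to $\PP^n\times Y''$ using a finite affine cover of $Y''$. A vertical path adapted to the pull-back is adapted to the original datum.

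\begin{defi}\label{relsk}
Let $\pi:B\to S$ be a morphism. A \emph{relative skeleton} over $S$ is a family of subsets $\Upsilon_K\subset B_K^\an$ for which there is a definable map $\tau:B\to\Gamma_0^N$ with the following properties.
\begin{itemize}
\item[(S1)] The map $(\pi,\tau)$ has finite fibres on $\Upsilon_K$.
\item[(S2)] For every datum $\cD$ on $B$ there is a datum $\cD'$ on $S$, independent of $K$, such that the following holds. If $u$ is a $\cD'$-adapted path in $S_K^\an$, each point of $\Upsilon_K$ above its origin is the origin of exactly one lift of $u$ in $\Upsilon_K$ along which $\tau$ is constant. This lift is $\cD$-adapted.
\item[(S3)] If $\Sigma\subset S^\an$ is a skeleton, so is $\Upsilon_k\cap\pi^{-1}(\Sigma)$.
\end{itemize}
We also call the set $\Upsilon=\Upsilon_k$ a relative skeleton.
\end{defi}

The notion is unchanged if $B$ is replaced by a locally closed subvariety containing $\Upsilon$.

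\begin{lem}\label{formal}
\begin{enumerate}
\item If $B\to S$ is quasi-finite, then $B^\an$ is a relative skeleton over $S$, with $\tau$ constant.
\item If $\Upsilon_2\subset B_2^\an$ is a relative skeleton over $B_1$ and $\Upsilon_1\subset B_1^\an$ is one over $S$, then the part of $\Upsilon_2$ above $\Upsilon_1$ is one over $S$.
\item Relative skeleta are stable under intersection with definable sets, and under finite unions of members lying in disjoint definable sets.
\item The map $\tau$ may be replaced by any definable map which determines it. So $\tau$ can be taken continuous when $B$ is quasi-projective.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Only (S2) needs proof. Partition $S$ into affine pieces $S_j$ over which $B$ and the charts of $\cD$ become finite, and put these finite morphisms into $\cD'$. An adapted path then lifts uniquely to $B$ and to each chart.

On $B\times_SS_j$, the definable sets of $\cD$ and the subvarieties $B_0$ are determined by finitely many functions $f_i$. Add to $\cD'$ the definable family of finite sets formed by the values of $(|f_i|)_i$ on the fibres. Along a lift, $(|f_i|)_i$ is continuous and lies in a fixed finite set, so it is constant. This gives (A1), and (A2) follows from the uniqueness of lifts of the path in $S$.

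For (2), use the pair of maps $\tau$ and lift twice. For (3), add the definable set to $\cD$, or record the index of the piece in $\tau$. For (4), add the new map to $\cD$.
\end{proof}

\section{Peak functions and the reduction map}

Let $S$ be irreducible, let $w$ be the coordinate on $\A^1$, and let $X\to B_0$ be a chart on $\A^1\times S$. After replacing $S$ by a dense normal affine open subset, we can put the chart in \emph{standard position}. This means that there are a monic $P\in\cO(S)[w]$ and an $\cO(S)[w]$-algebra $\cA$, free of finite rank, such that over $\{P\ne0\}$ the set $B_0$ is empty or everything, and $X$ is the reduced scheme of $\operatorname{Spec}\cA$.

Indeed, over $k(S)$ we may remove finitely many points of the line so that $B_0$ is empty or everything and $X$ is flat. Generators of $\cO(X)$, multiplied by powers of $P$, generate a finite torsion-free $k(S)[w]$-algebra. This algebra is free, and we spread it out.

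For $s\in S(L)$ put $C_s=(\operatorname{Spec}\cA_s)^\an$. It is finite and flat over $\A_L^{1,\an}$. Let $p_1,\dots,p_N$ be its points above $\eta_{a,r}$, and write $N=N(s,a,r)$. For $r>0$ and $f\in\cA_s$ we have
\begin{equation}\label{spec}
\|f\|_{a,r}:=\max_j|f(p_j)|=\max_i|c_i(f)(\eta_{a,r})|^{1/i},
\end{equation}
where the $c_i(f)\in L[w]$ are the coefficients of the characteristic polynomial of $f$.

We say that $f$ \emph{peaks} at $p_j$ if $\|f\|_{a,r}\neq0$ and the maximum is attained only at $p_j$. A family of elements of non-zero norm is \emph{orthogonal} if $\|ff'\|_{a,r}<\|f\|_{a,r}\|f'\|_{a,r}$ for distinct members $f,f'$. This says that their maxima are attained on disjoint sets. So an orthogonal family has at most $N$ members, and if it has $N$ then it contains a function peaking at each $p_j$. These remarks hold over any algebraically closed valued field, with the $p_j$ the extensions of the Gauss valuation.

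The next lemma is a variant of the Riemann--Roch argument of \cite[Theorem 7.1.1]{HL}.

\begin{lem}\label{bounded}
There is a finite subset of $\cA$ whose span $V_s\subset\cA_s$ contains a function peaking at each $p_j$, for all $L$, $s$, $a$ and $r>0$. Consequently $N(s,a,r)$ is a definable function.
\end{lem}
\begin{proof}
Let $\omega_1,\dots,\omega_\nu$ be a basis of $\cA$. Let $c$ bound the degrees in $w$ of the entries of their multiplication matrices, and put $e=\nu c$. We take the elements $w^i\omega_l$ with $i\le e$. For $f\in V_s$ we have $\deg c_i(f)\le i(e+c)$. After an affine change of $w$, assume that $(a,r)=(0,1)$.

Let $n\le\nu$ be the dimension over $L(w)$ of $(\cA_s\otimes L(w))_{\rm red}$. The image of $V_s$ in this algebra has dimension at least $n(e+1)$ over $L$. Since $L$ is large, the image has an orthonormal basis for \eqref{spec}. Its reduction $\widetilde V$ therefore has the same dimension, and it embeds in the product of the residue fields $\kappa_j$ of the $p_j$.

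Put $n_j=[\kappa_j:\widetilde L(\tilde w)]$, so that $\sum n_j\le n$. Reducing the characteristic polynomial, we see that the image of $\widetilde V$ in $\kappa_j$ consists of functions with poles bounded by $e+c$ times the polar divisor of $\tilde w$. So this image has dimension at most $n_j(e+c)+1\le n_j(e+c+1)$.

If no element of $V_s$ peaks at $p_1$, then $\widetilde V$ embeds in $\prod_{j\ne1}\kappa_j$. Hence $n(e+1)\le(n-1)(e+c+1)$, that is, $e+1\le(n-1)c$. This is false.

Thus for $r>0$, $N$ is the largest size of an orthogonal family in $V_s$, which is definable by \eqref{spec}. For $r=0$ definability is clear.
\end{proof}

By a \emph{normal cover} $S'\to S$ we mean the normalization of $S$ in a finite normal extension of $k(S)$. Its automorphism group $G$ acts transitively on the geometric fibres.

We use the following theorem of Ducros \cite[Th\'eor\`eme 2.8]{Du}. \emph{Let $M_0$ be an algebraically closed valued field, of any rank, and let $F$ be a finite extension of $M_0(w)$. There is a finite subset of $F$ whose absolute values separate the extensions of $\eta_{0,r}$ to $F\otimes_{M_0(w)}M(w)$, for every valued extension $M$ of $M_0$ and every $r\in|M^\times|$.}

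\begin{prop}\label{peak}
Let $D\subset\A^1\times S$ be closed and quasi-finite over $S$. After shrinking $S$, there are a normal cover $S'\to S$, functions $d_1,\dots,d_m\in\cO(S')$ whose graphs make up $D\times_SS'$, and a finite $G$-stable set $H\subset\cA\otimes_{\cO(S)}\cO(S')$ with the following property. For all $s'\in S'(L)$, all $j$ and all $r>0$, every point above $\eta_{d_j(s'),r}$ is the peak of a member of $H$.
\end{prop}
\begin{proof}
Let $N^*(s,a,r)$ be the largest size of an orthogonal family in $V_s$. This function is defined in every model of ACVF over $k$. It is at most the number of extensions of the Gauss valuation, and it equals $N$ in large fields. To a pair $(S',H)$ attach the formula in $(s,a,r)$ which says: for every $s'$ above $s$, the set $H(s')$ contains an orthogonal family of size $N^*(s,a,r)$.

Let $M$ be a model, let $(a,s)\in D(M)$ with $s$ above the generic point of $S$, and let $r\in|M^\times|$. The algebraic closure $M_0$ of $k(s)$ in $M$ contains $a$. By the theorem of Ducros, applied to each component, the extensions of $\eta_{a,r}$ over $M$ have distinct restrictions over $M_0$. Distinct extensions of a valuation to a finite field extension are incomparable. The approximation theorem therefore gives a peak function for each of them, and after clearing denominators these functions lie in $\cA\otimes_{\cO(S)}M_0$. Multiplying by an element of $\cO(S)$ and adding conjugates, we get a pair whose formula holds at $(s,a,r)$.

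Any two pairs are dominated by a third. By compactness, the formula of a single pair holds for all $r$ and all $(a,s)\in D$ with $s$ in a dense open subset of $S$. Finally enlarge $S'$ and shrink $S$ to obtain the $d_j$.
\end{proof}

\section{Lifting paths}

\subsection{Paths in discs}
\begin{prop}\label{disc}
For every datum $\cD$ on $\A^1\times S$ there is a definable set $Z\subset\A^1\times S\times\Gamma_0^N$ with the following property. Let $L\supset K$, $(a,s)\in(\A^1\times S)(L)$ and $R>0$. Suppose that $Z_{(a',s)}$ is the same for all $a'\in L$ with $|a'-a|<R$. Then the path $r\mapsto\eta_{a,r}$, $0\le r\le R$, in the fibre over $s$ has $\cD$-adapted image in $(\A^1\times S)_K^\an$.
\end{prop}
\begin{proof}
By Noetherian induction on $S$, and treating the charts separately, we may assume that $\cD$ has one chart and that it is in standard position. Let $Z_{(a,s)}$ record $|P|$, the absolute values of functions determining the definable sets of $\cD$, and the function $r\mapsto N(s,a,r)$. This is definable by Lemma \ref{bounded}.

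The absolute values are constant on the open disc $O=\{|w-a|<R\}$, hence on the path, including its endpoint. In particular $P$ has no zero on $O$. This proves (A1). For (A2) we may assume that $O$ lies in $B_0$.

\emph{Step 1: for every $a'\in O(L)$, the function $N(s,a',\cdot)$ is right continuous on $[0,R)$.} Apply simultaneous semistable reduction \cite[Theorem A]{ABBR} to the normalizations of the components of $C_s$. It gives a finite subtree of $\PP_L^{1,\an}$, which we may take to contain the images of the singular points of the reduced curve, with this property: the preimage of any closed disc which misses the tree is a disjoint union of closed discs.

Let $0<r_1<R$. The disc $O$ contains infinitely many disjoint closed discs of radius $r_1$, so one of them misses the tree. Let $a''$ be a centre of it. For $r<r_1$, the number $N(s,a'',r)$ counts the connected components of the preimage of the closed disc of radius $r$ around $a''$. So it is right continuous in $r$. By hypothesis $N(s,a',\cdot)=N(s,a'',\cdot)$.

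\emph{Step 2: lifts to $C_s$.} The map $C_s\to\A_L^{1,\an}$ is open and proper with finite fibres. Fix $r_0<R$, and choose disjoint neighbourhoods of the points above $\eta_{a',r_0}$. For $r$ slightly larger than $r_0$, each neighbourhood contains a point above $\eta_{a',r}$. By Step 1 it contains exactly one, and there are no others. Hence lifts exist and are unique for a short time. A lift on a half-open interval has a limit, since its cluster set is a connected subset of a finite fibre. So lifts exist and are unique up to $r=R$.

Let $O_1\subset O$ be a closed disc. By Lemma \ref{light}(1), the standard contraction of $O_1$ to its maximal point lifts to a retraction of the preimage of $O_1$ onto the fibre above that point. This fibre is the Shilov boundary of the preimage. The preimage is thus a disjoint union of affinoid domains with one Shilov point each, and every lift ends at the Shilov point of its domain. By the maximum principle, $|f|$ is non-decreasing along lifts for all $f\in\cO(X)\otimes K$.

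\emph{Step 3: descent to $K$.} By model completeness the hypothesis persists over every large extension $L'$ of $L$. By uniqueness, lifts over $L'$ project to lifts over $L$.

Let $p\in C_s$ lie above $\eta_{a,r_0}$, and let $x$ be its image in $X_K^\an$. Realize $p$ by an $L'$-point. The lift starting at that $L'$-point projects to a path which stays at $p$ until time $r_0$ and then follows the lift from $p$. Two field valued points above the same $x$ become equal in a common extension over $K$. It follows that the image $\gamma_x:[r_0,R]\to X_K^\an$ of the lift from $p$ depends only on $x$. Every point of $X_K^\an$ above the path arises as such an $x$.

Let $\gamma$ be any lift in $X_K^\an$ with $\gamma(r_0)=x$. By Step 2, for $r$ slightly larger than $r_0$ we have $\gamma(r)=\gamma_{x'}(r)$ for one of the finitely many $x'$ at time $r_0$. Continuity forces $x'=x$. So $\gamma=\gamma_x$ near $r_0$. Repeating this at the last time of agreement gives $\gamma=\gamma_x$ throughout.
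\end{proof}

\begin{cor}\label{divisor}
Let $Y$ be integral and projective, let $n\ge1$, and let $\cD$ be a datum on $\PP^n\times Y$. There are a blow-up $Y_1\to Y$ and a primitive form $\Delta$ on $\PP^n\times Y_1$, divisible by $x_0\cdots x_n$, with the following property. Over every $K$-point of $Y_1$, for every $z\in\PP_K^{n,\an}$ with $\Delta(z)\ne0$ and every $i$, the path
\[
\sigma\mapsto J^i_\sigma z,\qquad 0\le\sigma\le R_i(z):=\min_{m\ge1}\big(\|\Delta\|(z)/\|\partial_i^m\Delta\|(z)\big)^{1/m},
\]
is $\cD$-adapted. Moreover $R_i$ is continuous on $\{\Delta\ne0\}$, and $\|\Delta\|\le R_i\le1$.
\end{cor}
\begin{proof}
For each $i$, apply Proposition \ref{disc} to the coordinate $x_i/x_j$ on $\{x_j\ne0\}$, for some $j\ne i$. Apply Lemma \ref{prim} to the coordinates and to forms determining the resulting sets $Z$.

The number $R_i(z)\max_l|x_l|$ is the distance to the nearest zero of $\Delta$ in the $i$-th direction. It is at most $|x_i|$. On the open disc of this radius each of our forms is identically zero or has no zero, so its norm is constant. Hence the hypothesis of Proposition \ref{disc} holds. The inequality $\|\Delta\|\le R_i$ follows from $\|\partial_i^m\Delta\|\le1$.
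\end{proof}

\subsection{Paths in families of trees}
\begin{prop}\label{tree}
Let $D\subset\A^1\times S$ be closed and quasi-finite over $S$. Let $\cT_K\subset(\A^1\times S)_K^\an$ consist of the images of the points $\eta_{d,r}$, for $(d,s)\in D(L)$ and $r>0$. Then $\cT$ is a relative skeleton over $S$, with $\tau(a,s)=\min_{d\in D_s}|a-d|$.
\end{prop}
\begin{proof}
We have $\tau(\eta_{d,r})=r$, which gives (S1). For the rest we may stratify $S$. Consider a chart $X\to B_0$ in standard position. Since $P$ does not vanish on $\cT$, either $\cT$ misses $B_0$, or it lies in $B_0$ and $X$ agrees with $\operatorname{Spec}\cA$ above it. Assume the latter.

Take $S'$, $G$, $d_j$ and $H$ from Proposition \ref{peak}, and put $X'=\operatorname{Spec}(\cA\otimes\cO(S'))$. Above $\cT$, the space $X_K^\an$ is the quotient of $X'^{\an}_K$ by $G$. Enlarge $H$, keeping it $G$-stable, so that it contains $P$, the functions $w-d_j$, and any finite set of prescribed functions.

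For $u'\in S'^{\an}_K$, let $\iota_{j,r}(u')$ be the Gauss point above $u'$ with centre $d_j$ and radius $r$. The set of all these points is $G$-stable, so it is the preimage of $\cT_K$. Let $Z_j(u',r)$ be the finite set of vectors $|H|(x')=(|h(x')|)_{h\in H}$, for $x'\in X'^{\an}_K$ above $\iota_{j,r}(u')$. It is a definable family by (D2). The values $|w-d_j|$ identify the Gauss point, and the peak functions separate the points above it. Therefore
\begin{equation}\label{inj}
\text{a point $x'$ above $\cT_K$ is determined by its image $u'$ and by $|H|(x')$.}
\end{equation}

\emph{Proof of \textup{(S2)}.} By Lemma \ref{formal}(1), choose $\cD'$ so that adapted paths lift uniquely to $S'$, and the lifts are adapted to the $Z_j$ and to the identity chart of $S'$. Let $u$ be adapted, and let $x\in X_K^\an$ lie above $\cT_K$ and above the origin of $u$. Choose $x'$ above $x$, lying above $\iota_{j,r}(u'_0)$ say. Let $u'$ be the lift of $u$ from $u'_0$.

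Since $Z_j(u'(t),r)$ is constant, there is for each $t$ a unique point $x'(t)$ above $\iota_{j,r}(u'(t))$ with $|H|(x'(t))=|H|(x')$. The graph of $t\mapsto x'(t)$ is compact, so this is a path. Its image $x(t)$ is a lift of $u$ above $\cT_K$, along which $\tau$ and the absolute values of the prescribed functions are constant.

Consider any other lift from $x$, above $\cT_K$ and with $\tau=r$. Paths lift along quotients by finite groups \cite[Theorem II.6.2]{Br}, so it lifts to a path in $X'^{\an}_K$ from $x'$. This path lies above $u'$. Along it $|H|$ takes values in the fixed finite set $\bigcup_lZ_l(u'(t),r)$, so $|H|$ is constant. By \eqref{inj} the path is $x'(t)$. This proves uniqueness.

Next let $f\in\cA\otimes\cO(S')\otimes K$. By \eqref{spec}, the maximum of $|f|$ above $\iota_{j,r}(u'(t))$ is a maximum of expressions $(|b(u'(t))|\,r^l)^{1/i}$ with $b\in\cO(S')\otimes K$. So it is non-decreasing in $t$. Choose $h\in H$ peaking at $x'$. As $Z_j$ is constant, $h$ peaks at every $x'(t)$, with the same set of absolute values on the fibre. Apply the previous remark to $fh^m$, divide by $|h(x')|^m$ and let $m\to\infty$. We find that $|f(x'(t))|$ is non-decreasing. Since $|P|$ is constant, the same holds for $f\in\cO(X)\otimes K$.

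Apply all this to the identity chart of $\A^1\times S$, prescribing functions which determine the definable sets of $\cD$. This gives the unique lift in $\cT_K$, and (A1). For a chart of $\cD$, the paths $x(t)$ project to this lift, and they give (A2).

\emph{Proof of \textup{(S3)}.} Let $\Sigma\subset S^\an$ be a skeleton. A quasi-finite morphism to $\A^1\times S$ is piecewise a chart, so it suffices to consider $X$ as above. Let $X_*$ and $X'_*$ be the parts of $X^\an$ and $X'^{\an}$ lying above both $\cT$ and $\Sigma$.

The set $|H|(X'_*)$ is the union of the $Z_j(u',r)$ over all $j$, $r>0$ and $u'\in S'_\Sigma$. It is semi-linear by (D1), because $\Sigma$ is a skeleton. As $H$ may be enlarged, $X_*$ has semi-linear image under every definable map.

Let $\lambda$ be a definable map which is injective on $S'_\Sigma$. By \eqref{inj}, $(\lambda,|H|)$ is injective on $X'_*$. So a point of $X_*$ is determined by the set of values of $(\lambda,|H|)$ above it. These sets form a definable family, and (D1) gives a definable map which is injective on $X_*$.
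\end{proof}

\section{The theorem for $\PP^n\times Y$}

\begin{thm}\label{fib}
Let $Y$ be integral and projective, and let $\cD$ be a datum on $\PP^n\times Y$. There are a blow-up $Y'\to Y$ and a definable map $\theta:\PP^n\times Y'\to\Gamma_0^N$ with the following property. For every projective variety $Y''$ over $Y'$, there is a strong deformation retraction $h$ of $(\PP^n\times Y'')^\an$, with final map $\rho$ and image $\Upsilon$, such that:
\begin{enumerate}
\item every path $h(\cdot,z)$ is vertical and $\cD$-adapted;
\item $\Upsilon$ is a relative skeleton over $Y''$;
\item $\rho$ is constant on every connected subset of a fibre on which $\theta$ is constant.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $n$. For $n=0$ take the constant homotopy. Let $n\ge1$. Add to $\cD$ the functions $\|x_i\|$ and the identity charts of the sets $\{x_i\ne0\}\times Y_\alpha$, where $(Y_\alpha)$ is a finite affine cover of $Y$. Then
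\begin{equation}\label{mono}
\text{$\|f\|$ is non-decreasing along vertical $\cD$-adapted paths, for every form $f$.}
\end{equation}
In particular \emph{a vertical $\cD$-adapted loop is constant}.

\smallskip
\emph{Step 1: the algebraic choices.} We make a sequence of blow-ups $Y'\to Y_3\to Y_2\to Y_1\to Y$. Objects keep their names when they are pulled back.

(a) Apply Corollary \ref{divisor} to $\cD$. We get $Y_1$ and $\Delta$. Put $D=\{\Delta=0\}$. Its fibres over $Y_1$ are hypersurfaces.

(b) Choose forms $g_0,\dots,g_n$ over $k$, of degree $m\ge\dim Y+n$ and without common zero, such that the set
\[
\{x\in D_y:\ g_i(x)u_j=g_j(x)u_i\ \text{ for all } i,j<n\}
\]
is finite for all geometric points $y$ of $Y_1$ and $u$ of $\PP^{n-1}$. A general choice has this property. Indeed, for fixed $(y,u)$ we are cutting $D_y$ by $n-1$ freely varying forms. If the result is infinite, then one of the forms vanishes on a positive dimensional component of the locus cut out by the previous ones. This imposes at least $m+1$ conditions, while $(y,u)$ moves in dimension $\dim Y+n-1$.

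Let $g$ be the finite endomorphism $(g_0:\dots:g_n)$ of $\PP^n\times Y_1$, and write $w_0,\dots,w_n$ for the coordinates on its target. Put
\[
\beta=\max_{i<n}\|g_i\|,\qquad E=\{\beta=0\},\qquad\pi=(g_0:\dots:g_{n-1}).
\]
The set $E$ is finite over $Y_1$. The map $\pi$ goes from the complement of $E$ to $\PP^{n-1}\times Y_1$, and it is quasi-finite on $D\setminus E$.

(c) Let $\cD_1$ be the pull-back of $\cD$, with $\|\Delta\|$ and $\beta$ added. By Lemma \ref{formal}(1) there is a datum on the target of $g$ whose adapted paths have unique lifts under $g$, these lifts being $\cD_1$-adapted. Apply Corollary \ref{divisor} to that datum. We get $Y_2$ and a primitive form $\Pi$, divisible by $w_0\cdots w_n$. Write $R$ for the function $R_n$ attached to $\Pi$.

(d) Put $F=\PP^{n-1}\times Y_2$. Let $U\subset F$ be the open set where $w_0\ne0$ and $\Pi$ is not identically zero as a polynomial in $w_n$. The part of the target above $U$ is $\A^1\times U$, with coordinate $w_n/w_0$. Let $\cT$ be the relative skeleton which Proposition \ref{tree} attaches to the zeros of $\Pi$ there, and let $\tau_\cT$ be the distance to these zeros. By Lemma \ref{formal},
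\[
A_0=(D\setminus E)\cup(g^{-1}(\cT)\setminus D)
\]
is a relative skeleton over $F$ via $\pi$. Its map $\tau$ consists of the indicator function of $D$ together with $\tau_\cT\circ g$. We set the latter equal to $0$ on $D$ and wherever it is undefined.

Choose a continuous definable map $\nu$ on $\PP^n\times Y_2$ which determines $\tau$. Let $\cD_F$ be the datum on $F$ given by (S2) for the pull-back of $\cD_1$ with $\nu$ added.

(e) Apply the induction hypothesis to $\cD_F$. We get $Y_3$ and $\theta_F$. Let $\theta'$ consist of the indicator function of $E$ together with $\tau$ and $\theta_F\circ\pi$, both extended by $0$ on $E$. Choose forms $f_1,\dots,f_q$ on $\PP^n\times Y_3$ which determine $\theta'$.

(f) By Lemma \ref{prim}, choose $Y'$ and a primitive form $Q$, divisible by $\Pi\circ g$, such that in each fibre every $f_l$ is zero or divides $Q$. Put $e=\deg Q$.

From now on we work over a projective variety $Y''\to Y'$. Let $h_F$, $\rho_F$ and $\Upsilon_F$ be given by the induction hypothesis on $\PP^{n-1}\times Y''$. Put
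\[
\Omega=\{z:\ \|Q\|(z)\ge\|\Delta\|(z)^e\}.
\]
This compact set contains $D$. By \eqref{mono}, vertical $\cD_1$-adapted paths starting in $\Omega$ stay in $\Omega$. On $\Omega\setminus D$ we have $\Pi\circ g\ne0$. In particular $\Omega\cap E\subset D$.

\smallskip
\emph{Step 2: inflation.} Define
\[
s(z)=\min_{\alpha\ne0}\big(\|\Delta\|(z)^e/\|\partial^\alpha Q\|(z)\big)^{1/|\alpha|},
\]
omitting terms with zero denominator. Since $\|\partial^\alpha Q\|(z)=1$ for some $|\alpha|=e$, we have $s\le\|\Delta\|$. So $s$ is continuous, including along $D$.

The first homotopy applies $J^0_\sigma,\dots,J^n_\sigma$ in turn, each with $\sigma$ running from $0$ to $s(z)$, where $z$ is the initial point. It fixes $D$. Outside $D$ it leaves $\|\Delta\|$ unchanged, by \eqref{J}, and its paths are $\cD$-adapted by Corollary \ref{divisor}. Its final map is $\rho_1(z)=J_{s(z)}z$. By \eqref{J} and the choice of $s$,
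\begin{equation}\label{stop}
\|Q\|(\rho_1z)=\max\big(\|Q\|(z),\|\Delta\|(z)^e\big).
\end{equation}
Thus $\rho_1$ takes values in $\Omega$.

\smallskip
\emph{Step 3: the homotopy along curves.} The second homotopy is defined on $\Omega$. It fixes $D$. For $z\in\Omega\setminus D$ it is the unique lift from $z$, under $g$, of the path
\[
t\mapsto J^n_{tR(gz)}(gz).
\]
By (c) this lift exists and is $\cD_1$-adapted. It leaves $\pi$ and $\tau$ unchanged.

We check continuity with Lemma \ref{light}, for constants $c>0$. Away from $D$, use part (1) with $p=g$ on the invariant compact sets $\Omega\cap\{\|\Delta\|\ge c\}$. At points of $D\setminus E$, use part (2) with $p=(\pi,\|\Delta\|)$ on $\Omega\cap\{\beta\ge c\}$. The fibres in question are finite by (b). At points of $E$, use part (2) with $p$ formed by $\beta$ and the projection to $Y''^{\an}$.

In the target, the path enlarges a disc until it contains a zero of $\Pi$. So it ends in $\cT$, and it is constant if it starts in $\cT$. Hence the final map $\rho_2$ is a retraction of $\Omega$ onto the compact set
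\[
A=\Omega\cap(E\cup A_0),
\]
and this set is fixed throughout the homotopy.

\smallskip
\emph{Step 4: lifting the homotopy of the base.} The third homotopy is defined on $A$. It fixes $A\cap E$. For $z\in A\setminus E$ it is the unique lift in $A_0$ of $h_F(\cdot,\pi z)$ which starts at $z$ and has $\tau$ constant. By (d) this lift exists, is $\cD_1$-adapted and has $\nu$ constant. So it stays in $A$.

Continuity follows from Lemma \ref{light}(1) with $p=(\pi,\nu)$ on the sets $A\cap\{\beta\ge c\}$. At points of $E$ it follows as in Step 3. The final map $\rho_3$ is a retraction onto
\[
\Upsilon=\Omega\cap\big(E\cup(A_0\cap\pi^{-1}\Upsilon_F)\big),
\]
and this set is fixed throughout the homotopy. Apply Proposition \ref{tree} and Lemma \ref{formal} over $Y''$. They show that $\Upsilon$ is a relative skeleton over $Y''$.

\smallskip
\emph{Step 5: the image is fixed.} Let $h$ be the concatenation of the three homotopies. Put $\rho'=\rho_3\rho_2$ and $\rho=\rho'\rho_1$. We have proved (1) and (2). It remains to prove (3), and that $h$ fixes $\Upsilon$.

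We first claim that \emph{$\rho'$ is constant on every connected subset $C$ of a fibre of $\Omega$ on which $\theta'$ is constant.} If $C\subset E$, then $C$ is a point. Otherwise $C$ misses $E$, and $\rho_F(\pi C)$ is a point by induction. Then $\rho'(C)$ is a connected subset of $A_0$ on which $\pi$ and $\tau$ are constant. By (S1) it is a point.

Put $\theta=(\|f_l\|\circ\rho_1)_l$. This is a definable map on $\PP^n\times Y'$, by \eqref{J}. If $\theta$ is constant on a connected subset $C$ of a fibre, then $\theta'$ is constant on $\rho_1(C)$. The claim now gives (3).

Finally let $z\in\Upsilon$, and let $C$ be its path under the first homotopy. If $z\in D$, this path is constant. Otherwise $\|Q\|(z)\ge\|\Delta\|(z)^e>0$, so $\|Q\|$ is constant on $C$ by \eqref{stop} and \eqref{mono}. Hence $C\subset\Omega$. The norm of each factor of $Q$ is non-decreasing along $C$, so each is constant. Therefore every $\|f_l\|$ is constant on $C$, and so is $\theta'$. By the claim,
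\[
\rho(z)=\rho'(\rho_1z)=\rho'(z)=z.
\]
In either case $h(\cdot,z)$ is a vertical $\cD$-adapted loop, and so it is constant.
\end{proof}

\section{Proof of the main theorem}

We first record the absolute case.

\begin{cor}\label{abs}
Let $B$ be a projective variety and let $\cD$ be a datum on $B$. There is a strong deformation retraction of $B^\an$ onto a compact skeleton, all of whose paths are $\cD$-adapted.
\end{cor}
\begin{proof}
Choose a finite morphism $B\to\PP^m$, and let $\cD'$ be the datum on $\PP^m$ given by Lemma \ref{formal}(1). Apply Theorem \ref{fib} to $\cD'$ with $Y=\operatorname{Spec}k$. The image of the resulting homotopy is a skeleton, by (S3). Its paths lift uniquely to $B^\an$, and the lifts form a homotopy by Lemma \ref{light}(1). This is a strong deformation retraction onto the preimage of the skeleton.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\overline Y$ be a projective closure of $Y$. An immersion $X\to\PP^n$, together with $\phi$, identifies $X$ with a locally closed subvariety of $\PP^n\times\overline Y$. Apply Theorem \ref{fib} to the datum consisting of $X$ and $\xi$. We get a blow-up $\overline Y'\to\overline Y$, and we let $Y'$ be its part above $Y$.

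Given $Y''\to Y'$, choose a projective closure $\overline Y''$ of $Y''$ which maps to $\overline Y'$. Put $X''=X\times_YY''$. The homotopy $h$ of $(\PP^n\times\overline Y'')^\an$ preserves $X''$ and $\xi$. Its restriction to $X''^{\an}$ proves (1).

The image $\Upsilon$ of $h$ is a compact relative skeleton, and we may take its map $\tau$ to be continuous. Let $\cD'$ be the datum on $\overline Y''$ given by (S2) for $X''$ and $\xi$, with the subset $Y''$ added. Corollary \ref{abs} gives a $\cD'$-adapted strong deformation retraction $h'$ of $\overline Y''^{\an}$ onto a compact skeleton $\Sigma'$.

Its paths lift uniquely to $\Upsilon$ with $\tau$ constant. By Lemma \ref{light}(1), applied to the pair formed by the projection and $\tau$, the lifts form a homotopy $\tilde h'$. It is a strong deformation retraction of $\Upsilon$ onto the part $\Sigma$ above $\Sigma'$. By (S3), $\Sigma$ is a compact skeleton.

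On the source, run $h$ and then $\tilde h'$. On the target, run the constant homotopy and then $h'$. These two homotopies satisfy \eqref{compat}, and they preserve $X''$, $\xi$ and $Y''$. Their restrictions are strong deformation retractions onto the skeleta $\Sigma\cap X''^{\an}$ and $\Sigma'\cap Y''^{\an}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
Choose a projective closure $\overline Y$ of $Y$ and a finite morphism $\overline Y\to\PP^1$. Apply the preceding proof to the composite $X\to\PP^1$. Every blow-up of $\PP^1$ is an isomorphism. We enlarge $\cD'$, using Lemma \ref{formal}(1), so that adapted paths lift uniquely to $\overline Y$ and the lifts preserve $Y$.

By Lemma \ref{light}(1), the homotopy of $\PP^{1,\an}$ lifts to $\overline Y^\an$. It restricts to a strong deformation retraction $H_Y$ of $Y^\an$ onto a skeleton. The paths $\phi^\an(H_X(\cdot,x))$ and $H_Y(\cdot,\phi^\an(x))$ have the same origin and lift the same path in $\PP^{1,\an}$. So they coincide.
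\end{proof}

\section{The necessity of blowing up}

We prove Theorem \ref{counter}. Let $Y=\A^2$, with coordinates $x_1,x_2$ and origin $o$. Put $Y^\circ=\{x_1x_2\ne0\}$ and $u=x_2/x_1$. Fix $\lambda\in k$ with $0<|\lambda|<1$, and set
\[
f_0=u,\qquad f_1=u+1/u,\qquad f_2=u+\lambda/u.
\]
Write $f_i=p_i/q_i$ with $p_i,q_i$ homogeneous, $q_0=x_1$ and $q_1=q_2=x_1x_2$. Let $X$ be the disjoint union of the following subvarieties of $\A^2\times Y$, where $v,z$ are the coordinates on the first factor:
\begin{itemize}
\item for each $l\in\{x_1,x_2,x_1-x_2\}$, the varieties $\{z=0,\ l\ne0\}$ and $\{z(z-l)=0\}$;
\item for $i=0,1,2$, the variety $X_i=\{z(z-\Phi_i)=0\}$, where
\[
\Phi_i=(q_iv-p_i)(q_iv-p_i-q_ix_1).
\]
\end{itemize}
Each piece is open in $\A^1\times Y$, or finite and flat over it. So $X$ is affine, and $X\to Y$ is flat and surjective with fibres of pure dimension one.

Let $H_X$ and $H_Y$ be as in the theorem. Put $y_t=H_Y(t,y)$ and $\rho=H_Y(1,\cdot)$, and let $\Sigma$ be the image of $\rho$. The set $\Sigma$ is closed, and $H_X$ preserves each piece of $X$.

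\smallskip
\emph{Step 1: three lines are preserved.} The piece $\{z=0,\ l\ne0\}$ shows that $H_Y$ preserves $\{l\ne0\}$. Above this set the two sheets of $\{z(z-l)=0\}$ are disjoint, so $H_X$ preserves each of them there. By density it preserves each closed sheet, and hence their intersection. So $H_Y$ preserves the line $\{l=0\}$ as well. In particular it fixes $o$ and preserves $Y^\circ$.

\smallskip
\emph{Step 2: the homotopy on directions.} The fibre of $X_i$ above $o$ is a line with coordinate $v$. So $H_X$ induces a homotopy $a^i_t$ of $\A^{1,\an}$. We claim that for a net of points $y\in(Y^\circ)^\an$,
\begin{equation}\label{limit}
y\to o\ \text{ and }\ f_i(y)\to\zeta\in\A^{1,\an}\quad\Longrightarrow\quad f_i(y_t)\to a^i_t(\zeta).
\end{equation}

Above $Y^\circ$, the variety $X_i$ consists of two copies of $\A^1\times Y^\circ$, glued along the disjoint sections $v=f_i$ and $v=f_i+x_1$. Define a continuous map from its analytification to $\R/2\mathbb Z$ by
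\[
\chi=\pm\frac{|v-f_i|}{|v-f_i|+|v-f_i-x_1|},
\]
with opposite signs on the two sheets. It vanishes exactly on the first section. In the fibre above $y$, the two copies of the segment joining the sections form a circle $C_y$, on which $\chi$ has degree $\pm1$. Hence $\chi\circ H_X(t,\cdot)$ is surjective on $C_y$. So some $c_y\in C_y$ is carried by $H_X(t,\cdot)$ to the point $v=f_i$ above $y_t$.

On $C_y$ we have $|v-f_i|\le|x_1|$ and $|z|\le|q_ix_1|^2$. Therefore $c_y$ tends to the point $v=\zeta$ above $o$. The continuity of $H_X$ now gives \eqref{limit}.

\smallskip
\emph{Step 3: an infinite tree of fixed directions.} Write $a_t=a^0_t$. Every $\zeta\in\mathbb G_m^\an$ is the value of $u$ on a sequence in $(Y^\circ)^\an$ tending to $o$. Regard $f_1$ and $f_2$ as functions of $u$. Then \eqref{limit} shows that $a_t$ preserves $\mathbb G_m^\an$, and that $f_i\circ a_t=a^i_t\circ f_i$ there. Since the line $x_1=x_2$ is preserved, $a_t(1)=1$.

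Suppose that $c\in k^\times$ is fixed by every $a_t$, and that $f_i(c')=f_i(c)$. Then $t\mapsto a_t(c')$ is a path in a finite fibre of $f_i$, so $c'$ is fixed too. Thus $1/c$ and $\lambda/c$ are fixed. It follows that every $\lambda^m$, $m\in\mathbb Z$, is fixed.

Since $\rho$ is idempotent, \eqref{limit} shows that $a_1$ is idempotent on $\mathbb G_m^\an$. Its fixed set there is its image, which is connected. Hence $a_1$ fixes $\eta_{c,s}$ for all $s>0$ and all $c\in\{0\}\cup\lambda^{\mathbb Z}$.

\smallskip
\emph{Step 4: $\Sigma$ contains collars of these lines.} Fix such a $c$, and fix $s_0>0$. Let $\zeta^c_{s,\delta}$ be the monomial point with radii $(s,\delta)$ in the coordinates $(u-c,x_1)$. We claim that $\zeta^c_{s,\delta}\in\Sigma$ for all $s$ close to $s_0$ and all small $\delta>0$.

Put $\operatorname{trop}=(|u-c|,|x_1|)$. Define $\Psi(s,\delta)=\operatorname{trop}(\rho(\zeta^c_{s,\delta}))$ for $\delta>0$, and $\Psi(s,0)=(s,0)$. This map is continuous, by \eqref{limit} and Step 3. It sends $\{\delta>0\}$ into itself. Extend it to $\delta<0$ by reflection. It then maps the boundary of a rectangle around $(s_0,0)$ to a loop of winding number $\pm1$ around that point. Consequently $\operatorname{trop}(\Sigma\cap(Y^\circ)^\an)$ contains all $(s,\delta)$ close to $(s_0,0)$ with $\delta>0$.

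Now consider a point of the torus $\{x_1\ne0,\ u\ne c\}$ which is not monomial. At that point some polynomial in $u-c$ and $x_1$ is smaller than its largest term. This is an open condition, and it forces two terms to have the same absolute value. So the point has a neighbourhood whose image under $\operatorname{trop}$ lies in finitely many curves. The map $\operatorname{trop}$ is proper on the torus, and $\Sigma$ is closed. If $\zeta^c_{s,\delta}$ were not in $\Sigma$, the image of $\Sigma$ would therefore be nowhere dense near $(s,\delta)$. This proves the claim.

\smallskip
\emph{Step 5: conclusion.} Apply Step 4 with $s_0=|\lambda|^m$, for $c=0$ and for $c=\lambda^m$. The two collars coincide for $s\ge s_0$ and are disjoint for $s<s_0$. Together they form the product of a tripod with an interval, whose spine is
\[
I_m=\{\zeta^0_{|\lambda|^m,\delta}:\ 0<\delta<\varepsilon_m\}
\]
for some $\varepsilon_m>0$. By invariance of domain, no point of $I_m$ has a neighbourhood in $\Sigma$ which embeds in $\R^2$.

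Suppose that $\Sigma$ is a union of open simplices of a finite simplicial complex. Compact subsets of $Y^\an$ have dimension at most two \cite[Theorem 3.2.6]{B1}, so these simplices have dimension at most two. Every $I_m$ therefore lies in the union of the vertices and edges of the complex. But the sets $I_m\cup\{o\}$ are infinitely many arcs which issue from $o$ and are otherwise disjoint. A finite graph contains no such family. This proves Theorem \ref{counter}.\qed

\end{document}
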